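\documentclass{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\DeclareMathOperator{\Ad}{Ad}
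\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\vol}{vol}

\title[Chern--Simons theory for every compact Lie group]{Equivariant gerbes and Chern--Simons theory\\ for every compact Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact Lie group, not assumed connected, and let $\lambda\in H^4(BG;\Z)$ be a positive level. The conjugation-equivariant gerbe on $G$ determined by $\lambda$ centrally extends all the twisted loop groups of $G$. We prove that the positive energy representations of these extensions form a unitary modular tensor category. This constructs quantum Chern--Simons theory for every compact gauge group and every positive level, with the Dijkgraaf--Witten and Wess--Zumino--Witten theories as the two extreme cases. We also realize each of these categories by a completely rational conformal net.
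\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gerbe connections are the classical actions of a family of field theories, and their classification is a first step toward quantizing those theories. For a compact Lie group $G$ acting on $M$, Park and Redden \cite{PR} classified equivariant gerbe connections by the differential cohomology group $\widehat H^3_G(M)$, and they gave a model of equivariant $p$-gerbe connections classified by $\widehat H_G^{p+2}(M)$. The two basic $G$-manifolds are a point and $G$ with the conjugation action. They are related by transgression,
\begin{equation}\label{Eq:Transgression}
\widehat H^4_G(\pt)\cong H^4(BG;\Z)\longrightarrow H^3_G(G;\Z),\qquad \lambda\longmapsto\tau_\lambda .
\end{equation}
The \emph{level} $\lambda$ is the action of a Chern--Simons theory, and $\tau_\lambda$ is the gerbe of a gauged Wess--Zumino--Witten model. Neither requires $G$ to be connected.

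Moore--Seiberg \cite{MS} and Dijkgraaf--Witten \cite{DW} predicted a quantum theory for every compact $G$ and every positive $\lambda$. In mathematical terms this asks for a modular tensor category, which produces a 3-dimensional topological field theory by \cite{RT,Tur}. For finite $G$ the category is a twisted Drinfeld double \cite{DW,FQ}. For connected $G$ it comes from the loop group; see \cite{Was,Gui} for simply connected groups, \cite{DX,FHLT} for tori, and \cite{Hen} in general. For arbitrary compact $G$, Freed--Hopkins--Teleman found what the Grothendieck group should be \cite{FHT1} and built a 2-dimensional theory on it \cite{FHT2}. To our knowledge, the category itself has not been constructed in this generality.

One would like to start from the category of the identity component $G_0$ and gauge the finite group $\Gamma=G/G_0$. Gauging meets obstructions in degrees three and four of the cohomology of $\Gamma$, and when these vanish it depends on further choices \cite{ENO,CGPW}. If $G=G_0\rtimes\Gamma$ and $\lambda$ vanishes on $\Gamma$, then $\Gamma$ acts on the chiral theory of $G_0$, and orbifold theory takes care of both problems \cite{Xu,Mug}. In general there is no such action. The difficulty is to make the level $\lambda$ remove the obstructions and fix the choices.

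We do this by comparing two categories. The first, $\Rep(G,\lambda)$, involves no choices. The gerbe $\tau_\lambda$ centrally extends the gauge group of each principal $G$-bundle on the circle, and an object assigns to each bundle a positive energy representation of this extension. The second, $\cC_F$, depends on a finite group $F\to G$ that meets every component and on which $\lambda$ has been trivialized. Paths in $G$ with endpoints in $F$ form a commutative algebra $B$ in the $F$-orbifold of a known chiral theory, and $\cC_F$ is the category of local $B$-modules. The multiplication of $B$ is read off from the gerbe, so no obstruction class has to be computed.

Our main results are Theorems \ref{Thm:Equivalence} and \ref{Thm:Main}. The first is an equivalence of categories
\begin{equation}
\Rep(G,\lambda)\overset{\simeq}{\longrightarrow}\cC_F .
\end{equation}
The second says that the fusion product and braiding obtained from it do not depend on $F$, and that
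\begin{equation}
\Rep(G,\lambda)\ \text{ is a unitary modular tensor category}
\end{equation}
for every compact Lie group $G$ and every positive $\lambda\in H^4(BG;\Z)$.

As applications, we obtain Chern--Simons invariants for all these gauge groups, recover the finite and connected theories, and identify the Grothendieck group with twisted equivariant $K$-theory. Theorem \ref{Thm:Net} shows that $\Rep(G,\lambda)$ is always the representation category of a rational chiral conformal field theory.

Several ingredients are due to others. The path group is modelled on the strict string 2-group of \cite{BCSS}, and letting it act on a local von Neumann algebra goes back to Stolz--Teichner \cite{ST}. For finite $G$, Evans--Gannon \cite{EG} realized twisted doubles by local extensions of untwisted orbifolds, and our algebra generalizes that method. The analytic input is the complete rationality of loop group nets \cite{Gui,DX} and M\"uger's theory of twisted sectors \cite{Mug}.

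Section \ref{Sec:Background} fixes notation and states the results we quote. Section \ref{Sec:Rep} defines $\Rep(G,\lambda)$ and replaces positivity of energy by a local condition. Section \ref{Sec:Algebra} constructs $B$ and proves the main theorems, and Section \ref{Sec:Applications} contains the applications.

\section{Background and conventions}\label{Sec:Background}

Throughout, $G$ is a compact Lie group and $\Gamma=G/G_0$. Let $S$ be the universal cover of $[G_0,G_0]$, let $T$ be the identity component of the center of $G_0$, and put
\[ K=S\times T,\qquad Z=\ker(K\to G_0). \]
The group $Z$ is finite and central, and it meets $T$ trivially. Conjugation by $g\in G$ lifts to $K$, and we write the lift as $k\mapsto gkg^{-1}$. The circle is $\R/\Z$, and all Hilbert spaces are separable.

\subsection{Levels and multiplicative gerbes}
A class $\lambda\in H^4(BG;\Z)$ restricts to a quadratic form on the cocharacter lattice of a maximal torus. We assume that $\lambda$ is \emph{positive}, meaning that this form is positive definite, and we write $\langle\,,\rangle$ for the associated even bilinear form. For finite $G$ every level is positive.

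\begin{lemma}[c.f. \cite{Bry}]\label{Lem:Lift}
For the simplicial manifold $B_\bullet G$, there is a natural isomorphism $\mathbb H^3(B_\bullet G;\underline{S}^1\to\Omega^1)\cong H^4(BG;\Z)$.
\end{lemma}
\begin{proof}
Since $G$ is compact, $H^p(B_\bullet G;\Omega^q)=0$ for $p\neq q$ \cite{Bot}. The case $q=1$ identifies the left side with $H^3(B_\bullet G;\underline S^1)$. The case $q=0$ and the exponential sequence identify this with $H^4(BG;\Z)$.
\end{proof}

Thus $\lambda$ determines a multiplicative gerbe with connective structure on $G$, uniquely up to isomorphism. If $X$ is a point or an interval, let $\cG(X)$ be the groupoid of \emph{lifts} $\hat\gamma$. A lift is a smooth map $\gamma\colon X\to G$ together with a trivialization of the pulled back gerbe and its connective structure. Two trivializations differ by a circle bundle with connection on $X$, and such a bundle is trivialized by parallel transport. This gives the following properties.
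\begin{itemize}
\item $\cG(X)$ is a 2-group. Its group of isomorphism classes is $C^\infty(X,G)$, and the automorphism group of each object is a central $S^1$.
\item Pullback in $X$ is monoidal, and lifts can be glued.
\item An isomorphism between two lifts of $\gamma$ can be prescribed at one point, and it then extends uniquely.
\end{itemize}
We will use the following consequence several times.

\begin{lemma}\label{Lem:Commute}
If one lift is identified with the unit to the right of a point, and another to the left of it, then their two products are canonically isomorphic, compatibly with these identifications.
\end{lemma}
\begin{proof}
Use the unit constraints on each side of the point. The two isomorphisms agree at the point, because the left and right unit constraints coincide on $1\otimes1$.
\end{proof}

For a bounded open interval $J\subset\R$, an element of $\tL_JK$ is an isomorphism class of the following data: a smooth map $\nu\colon\R\to K$ with compact support in $J$, a lift of its image in $G$, and identifications of the lift with the unit on both sides of the support. This is a central extension by $S^1$ of the group of such maps. Any smooth $\gamma\colon J\to G$ acts on it by conjugation, independently of a lift of $\gamma$.

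\subsection{Twisted loop groups}
Define a groupoid $\cL$ as follows. Its objects are the objects $\hat g$ of $\cG(\pt)$. A morphism $\hat g\to\hat h$ is an isomorphism class of pairs consisting of $\hat\gamma\in\cG(\R)$ and an isomorphism
\begin{equation}\label{Eq:Morphism}
\hat h\cdot\hat\gamma(\,\cdot+1)\cong\hat\gamma\cdot\hat g .
\end{equation}
Morphisms are composed by multiplication. If the lifts are forgotten, this is the groupoid of principal $G$-bundles on the circle, each presented by its clutching element. So $\cL$ is a central extension of that groupoid by $S^1$, and its isomorphism classes are the conjugacy classes of $\Gamma$. The morphisms with $\gamma$ constant form a central extension of the conjugation groupoid of $G$, which is the equivariant gerbe $\tau_\lambda$.

Write $\tL_gG$ for the automorphism group of $\hat g$. It is a smooth central extension of the twisted loop group $L_gG=\{\gamma\mid\gamma(t+1)=g^{-1}\gamma(t)g\}$, and translations of $\R$ act on it; we call them rotations. Let $\tL_gK$ be its pullback to $L_gK$. The image of $\tL_gK$ in $\tL_gG$ is normal and has finite index.

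If $J$ has length at most one, twisted periodic extension gives an embedding $i_J\colon\tL_JK\to\tL_gK$, which remains injective in $\tL_gG$. From the definitions,
\begin{equation}\label{Eq:Local}
\hat\gamma\, i_J(\nu)\,\hat\gamma^{-1}=i_J(\gamma\nu\gamma^{-1}),\qquad i_{J+1}\big(\nu(\,\cdot-1)\big)=i_J(g\nu g^{-1}).
\end{equation}
By Lemma \ref{Lem:Commute}, the subgroups attached to disjoint arcs of the circle commute. Those attached to arbitrarily short arcs generate $\tL_gK$, by a partition of unity argument and because every class in $\pi_1K$ has a representative with short support.

\begin{example}[The untwisted group]\label{Ex:Untwisted}
For $\hat g=1$ we write $\tL K$. It carries a natural action of the diffeomorphisms of the circle preserving orientation, and a natural splitting over the constant loops. Since $H^4(BK)=H^4(BS)\oplus H^4(BT)$, it is a product of two extensions. That of $LS$ is the usual affine extension at level $\lambda|_S$ \cite{Bry,Wal}. On $T$ write $\lambda=\sum b_{ij}x_ix_j$ with characters $x_i$. By the uniqueness in Lemma \ref{Lem:Lift}, the gerbe is the corresponding sum of Deligne cup products. So the extension of $LT$ has cocycle $\prod\operatorname{hol}(x_i\gamma\cup x_j\gamma')^{b_{ij}}$, and it is the usual extension of the even lattice $\pi_1T$ \cite{PS}. We fix orientations so that positive levels have positive energy representations.
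\end{example}

\subsection{Loop group nets and their twisted sectors}
Let $(\pi,H_0)$ be the vacuum representation of $\tL K$. It is the unique irreducible positive energy representation with a lowest energy vector fixed by $K$, and this vector is unique up to scale. For $J$ of length less than one, put
\[ \cA(J)=\pi(\tL_JK)'' . \]
This is the tensor product of an affine net and a lattice net. It is diffeomorphism covariant and completely rational, and its irreducible representations are the irreducible positive energy representations of $\tL K$ \cite{Gui,DX}. In particular the $\cA(J)$ are type III factors, and the algebras of complementary arcs are each other's commutants (Haag duality). Moreover $\cA(J)$ is generated by the algebras of the two intervals left after removing a point (strong additivity). Every representation of $\cA$ is a direct sum of irreducibles of finite dimension, and the finite sums form a unitary modular tensor category $\Rep\,\cA$ \cite{KLM}.

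Conjugation by $g\in G$ on $\tL K$ commutes with diffeomorphisms and preserves the splitting over $K$. It is therefore implemented by a unique unitary $U(g)$ that fixes the vacuum. Then $U$ is a representation of $G$ by symmetries of $\cA$, and $U(g)=\pi(k)$ if $g$ is the image of $k\in K$. A smooth map $\gamma\colon\bar J\to G$ is the product of a constant and the restriction of a loop in $K$. Hence conjugation by $\gamma$ extends to a normal automorphism
\begin{equation}\label{Eq:Alpha}
\alpha_\gamma\colon\cA(J)\to\cA(J),\qquad\alpha_\gamma(\pi(\nu))=\pi(\gamma\nu\gamma^{-1}).
\end{equation}

Let $\cA_\infty$ be the union of the $\cA(I)$ with $\bar I\subset(0,1)$. An endomorphism $\rho$ of $\cA_\infty$ is \emph{$g$-localized in $I$} if it is the identity to the left of $I$ and equals $\alpha_g$ to the right. It is a \emph{$g$-sector} if, in addition, it is unitarily equivalent to one that is $g$-localized in any prescribed interval. Let $\cD_g$ be the category of $g$-sectors of finite dimension, with a zero object adjoined. Morphisms are intertwining operators. The tensor product is composition, with $s\otimes t=s\rho(t)$ when $s$ has source $\rho$, and $G$ acts by ${}^a\rho=\alpha_a\rho\alpha_a^{-1}$.

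\begin{thm}[\cite{Mug}]\label{Thm:Mueger}
Let $F\to G$ be a homomorphism from a discrete group. Then $\cD=\bigoplus_{f\in F}\cD_f$ is a braided $F$-crossed category. For $\rho\in\cD_f$, the braiding $\rho\sigma\to{}^f\!\sigma\,\rho$ is the identity operator whenever $\rho$ is localized to the left of $\sigma$. If $F$ is finite, then $\cD$ is a unitary fusion category, $\cD_1=\Rep\,\cA$, and every $\cD_f$ is nonzero. If moreover $F$ acts faithfully, the equivariantization $\cD^F$ is the representation category of the fixed point net.
\end{thm}

The theorem holds for symmetries of any completely rational net. M\"uger treats faithful actions, and the other statements follow by pulling back from the image of $F$.

\begin{rem}\label{Rem:Sectors}
If $\gamma$ equals $1$ near $0$ and $g$ near $1$, then $\alpha_\gamma$ is an invertible $g$-sector, since multiplying $\gamma$ by a loop changes it by an inner automorphism. Every component of $G$ contains an element of finite order, so all $\cD_g$ are nonzero. Any $g$-sector $\rho$ is a summand of $(\rho\sigma)\bar\sigma$ with $\sigma\in\cD_{g^{-1}}$, and $\rho\sigma$ is untwisted. Thus $\rho$ is a direct sum of irreducibles of finite dimension, and $\cD_g$ consists of the sectors of finite length.
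\end{rem}

\begin{rem}
If $G$ is finite, then $\cA=\C$. In that case $\cD_f$ should be read as the category $\Hilb$ of finite-dimensional Hilbert spaces. The arguments below then apply with the operator algebras omitted.
\end{rem}

\subsection{Two constructions of modular categories}
An object of $\cD^F$ is an object $X=\bigoplus X_f$ with unitaries $u_a\colon{}^aX\to X$ satisfying $u_{aa'}=u_a\,\alpha_a(u_{a'})$. The braiding on $X_f\otimes Y$ is the crossed braiding followed by $u_f\otimes1$. A right module $(X,\mu)$ over a commutative algebra $B$ in a braided category is \emph{local} if $\mu\circ c_{B,X}\circ c_{X,B}=\mu$. Local modules form a braided category under $\otimes_B$ \cite{Par}.

\begin{thm}[\cite{DGNO,KO,BKL}]\label{Thm:Standard}\
\begin{enumerate}
\item Let $F$ be finite, and let $\cD$ be a faithfully graded unitary braided $F$-crossed fusion category with $\cD_1$ modular. Then $\cD^F$ is a unitary modular tensor category of global dimension $|F|^2\dim\cD_1$.
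\item Let $B$ be a commutative Q-system with $\Hom(1,B)=\C$ in a unitary modular tensor category $\cM$. Then the local $B$-modules form a unitary modular tensor category of global dimension $\dim\cM/(\dim B)^2$.
\end{enumerate}
\end{thm}

\section{The category of positive energy representations}\label{Sec:Rep}

\subsection{The definition}
All representations are unitary, with the central $S^1$ acting by scalar multiplication.

\begin{defn}
A representation $W$ of $\tL_gK$ is \emph{locally normal} if, for each $J$ of length less than one, the map $\pi(\nu)\mapsto W(i_J\nu)$ extends to a normal representation of $\cA(J)$. If $g$ has finite order, $W$ has \emph{positive energy} if it is strongly continuous and the rotations are implemented by a one-parameter group whose generator is bounded below.
\end{defn}

\begin{defn}
An object of $\Rep(G,\lambda)$ is a representation $W$ of the groupoid $\cL$ on Hilbert spaces such that, for each $\hat g$ with $g$ of finite order, the representation of $\tL_gK$ has finite length and positive energy. Morphisms are bounded intertwiners.
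\end{defn}

\begin{rem}
It is equivalent to impose these conditions on $\tL_gG$, since the index is finite. For the energy condition, embed $W$ in the representation induced from the image of $\tL_gK$. Rotations act there, and the relevant commutants are finite-dimensional, so the generator can be corrected by a bounded operator to preserve $W$ and is bounded below. The simple objects of $\Rep(G,\lambda)$ are therefore pairs: a $G$-bundle on the circle, and an irreducible positive energy representation of its gauge group at level $\lambda$.
\end{rem}

\subsection{Twisted loops and twisted sectors}
From now on we fix the complementary arcs
\[ I=(\tfrac13,\tfrac23),\qquad J=(-\tfrac13,\tfrac13), \]
and we write $\Omega=\tL_{(0,1)}K$, regarded as a subgroup of every $\tL_gK$.

\begin{lemma}\label{Lem:Sectors}
Nonzero locally normal representations $W$ of $\tL_gK$ are equivalent to $g$-sectors $\rho$. If $\rho$ is localized in $I$, the corresponding representation acts on $H_0$ by
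\begin{equation}\label{Eq:Dictionary}
W(\nu)=\rho(\pi(\nu))\quad(\nu\in\Omega),\qquad W(i_Jn)=\pi(n)\quad(n\in\tL_JK).
\end{equation}
\end{lemma}
\begin{proof}
Let $W$ be given. All nonzero normal representations of the type III factor $\cA(J)$ are equivalent, so we may arrange the second formula, and we use the first to define $\rho$. By \eqref{Eq:Local}, $\rho$ is the identity to the left of $I$ and is $\alpha_g$ to the right. It preserves $\cA_\infty$ by Haag duality. Repeating this with other arcs around $0$ shows that $\rho$ is a sector. By strong additivity, an operator intertwining the actions of $\Omega$ also intertwines those of $\tL_JK$. These two subgroups generate, so $W\mapsto\rho$ is fully faithful.

Conversely, let $\rho$ be localized in $I$. The group $\tL_gK$ is the product of the normal subgroups $\Omega$ and $i_J\tL_JK$. They meet in the loops supported in $J\setminus\{0\}$, where the two formulas \eqref{Eq:Dictionary} agree by \eqref{Eq:Local}. It remains to check that
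\begin{equation}\label{Eq:Conjugation}
W(\nu)\,\pi(n)\,W(\nu)^*=\pi(\nu n\nu^{-1}),
\end{equation}
where $\nu$ is extended to $J$ by twisted periodicity. This holds if $n$ is supported away from $0$, since it is then an identity in $\Omega$. By \eqref{Eq:Alpha}, both sides are normal homomorphisms of $\cA(J)$ applied to $\pi(n)$. Strong additivity gives \eqref{Eq:Conjugation} for all $n$.

The resulting $W$ is normal on intervals with closure in $(0,1)$. If $J'$ contains $0$, choose a unitary $v$ with $\Ad v\circ\rho$ localized in the complement of $J'$. Then $W\circ i_{J'}$ agrees with $\Ad v^*\circ\pi$ on loops supported away from $0$. It also agrees on loops supported in $J\cap J'$, by strong additivity. These generate $\tL_{J'}K$. All remaining intervals are contained in integer translates of these, and are covered by \eqref{Eq:Local}.
\end{proof}

\subsection{Positive energy is a local condition}

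\begin{prop}\label{Prop:Energy}
Let $g$ have finite order. A finite length representation of $\tL_gK$ has positive energy if and only if it is locally normal.
\end{prop}
\begin{proof}
Suppose $W$ is locally normal. A loop near the identity is a product of two local loops depending continuously on it, so $W$ is strongly continuous. By \eqref{Eq:Local}, $W$ restricts to an ordinary representation of the net of $g$-fixed points. That net contains the operators implementing diffeomorphisms supported in arcs. In any of its representations, the rotations are implemented by a one-parameter group with positive generator, whose elements are products of such local operators \cite{DFK,Wei}. A diffeomorphism and a loop that both have short support are supported in a common arc. So these operators act geometrically on all of $W(\tL_gK)$, and $W$ has positive energy.

For the converse we may take $W$ irreducible. The subgroups $\tL_gS$ and $\tL_gT$ commute, because they do so locally. Hence $W$ is a tensor product, and we treat the factors separately.

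For $S$ we count. Irreducible positive energy representations are determined by integrable highest weight modules of the twisted affine algebra; see \cite{PS,FHT1}, and \cite{Zel} for the existence of smooth vectors. These are simple $g$-twisted modules of the affine vertex operator algebra \cite{Li}. By \cite{DLM}, their number is at most the number $N$ of untwisted simple modules fixed by $g$. On the other hand, in a faithfully graded braided crossed extension of a modular category, the number of simple objects of degree $g$ is the number of $g$-fixed simple objects of degree $1$ \cite{Bis}. So the net of $S$ has exactly $N$ irreducible $g$-sectors. By Lemma \ref{Lem:Sectors} and the first paragraph, they give $N$ inequivalent irreducible positive energy representations. These must be all of them.

For $T$, write $L_gT=V\times Y$. Here $V$ consists of the loops $\exp\xi$ with $\xi$ twisted periodic of mean zero, and $Y$ consists of the loops with constant logarithmic derivative. For any twisted periodic $\xi$, the commutator of $\exp\xi$ and $\gamma$ in the extension is
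\[ \exp\Big(\pm2\pi i\int_0^1\langle\xi,\gamma^{-1}d\gamma\rangle\Big), \]
since this holds for local loops and both sides are bimultiplicative. Thus the extensions of $V$ and $Y$ commute. The first is a Heisenberg group with a unique irreducible positive energy representation \cite[\S9.5]{PS}. For the second, the commutator defines a map from $Y$ to its Pontryagin dual, which has finite kernel and cokernel because $\lambda$ is definite. By the Stone--von Neumann--Mackey theorem, any two irreducible positive energy representations of $\tL_gT$ therefore differ by a character $\chi$ of $Y=L_gT/V$.

At least one of them is locally normal, because $g$-sectors exist. On the loops $\exp\xi$, the character has the form $\exp(2\pi i\int_0^1\langle\xi,\eta\rangle\,dt)$ for a constant $\eta$. The map $T\to\Hom(\pi_1T,S^1)$ given by $\langle\,,\rangle$ is onto. So on the loops supported in a given interval, $\chi$ is the commutator with a path $t\mapsto y\exp(\pm t\eta)$ for some $y\in T$. By \eqref{Eq:Alpha}, tensoring with $\chi$ preserves local normality.
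\end{proof}

By \eqref{Eq:Local} and \eqref{Eq:Alpha}, local normality passes between isomorphic objects of $\cL$. Hence $\Rep(G,\lambda)$ is the category of representations of $\cL$ that are locally normal and of finite length at one object in each isomorphism class, or equivalently at all objects.

\section{Local modules over an algebra of paths}\label{Sec:Algebra}

We now construct the second category. Its input is a way of making the 2-group $\cG(\pt)$ strict over enough of $G$.

\begin{defn}
A \emph{frame} is a countable group $F$ with a monoidal functor $F\to\cG(\pt)$, $f\mapsto\hat f$, such that the composite $F\to G\to\Gamma$ is onto.
\end{defn}

The map $F\to G$ need not be injective. We usually omit it from the notation.

\begin{lemma}\label{Lem:Frame}
Finite frames exist.
\end{lemma}
\begin{proof}
The normalizer of a maximal torus meets every component of $G$. It is an extension of a finite group by a torus, and the extension class comes from a finite subgroup of the torus. So some finite subgroup $F_1\subset G$ meets every component. The obstruction to lifting it to $\cG(\pt)$ lies in $H^3(F_1;S^1)=H^3(F_1;\Q/\Z)$. Write $F_1$ as a quotient of a free profinite group. That group has cohomological dimension at most one, so the obstruction vanishes on one of its finite quotients $F\to F_1$.
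\end{proof}

\subsection{The algebra}
Fix a frame $F$, and let $\cD=\bigoplus_{f\in F}\cD_f$. If $F$ is infinite, we adjoin countable direct sums.

Let $P$ be the group of isomorphism classes of the following data:
\begin{itemize}
\item \emph{labels} $a,b\in F$;
\item a lift $\hat\gamma\in\cG([0,1])$, where $\gamma$ equals $a$ near $0$ and $b$ near $1$;
\item isomorphisms $\hat\gamma(0)\cong\hat a$ and $\hat\gamma(1)\cong\hat b$.
\end{itemize}
The product is pointwise, and uses the monoidal structure of the frame at both ends. It is strictly associative on isomorphism classes. An element $p\in P$ supplies the isomorphism \eqref{Eq:Morphism}, so for every $f\in F$ it defines a morphism
\begin{equation}\label{Eq:PathMorphism}
p\colon f\longrightarrow afb^{-1}\quad\text{in }\cL,
\end{equation}
compatibly with products. By \eqref{Eq:Alpha} it also defines an automorphism $\alpha_p$ of $\cA_\infty$, and $\alpha_p\alpha_q=\alpha_{pq}$.

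The constant paths form a copy of $F$ in $P$. If $P_0$ is the subgroup where $a=1$, then $P=P_0\rtimes F$. A path starting at $1$ lifts uniquely to $K$. Recording its endpoint there, together with $b$, identifies
\[ E:=P_0/\Omega\cong K\times_GF . \]
There is an exact sequence
\begin{equation}\label{Eq:Exact}
1\longrightarrow Z\longrightarrow E\longrightarrow F\longrightarrow\Gamma\longrightarrow1 .
\end{equation}

Suppose that $p\in P_0$ has right label $b$ and is constant on $[t,1]$, and that $q\in P_0$ is constant on $[0,t]$. We then say that $p$ lies to the left of $q$. In this case Lemma \ref{Lem:Commute} shows that $b^{-1}p$ commutes with $q$, so
\begin{equation}\label{Eq:Braid}
pq=(bqb^{-1})\,p\quad\text{in }P .
\end{equation}

For $p\in P_0$ with right label $b$, the automorphism $\alpha_p$ is an invertible object of $\cD_b$. If $p$ and $p'$ represent the same $e\in E$, we have the unitary
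\begin{equation}\label{Eq:Transition}
\pi(p'p^{-1})\colon\alpha_p\longrightarrow\alpha_{p'} .
\end{equation}
These unitaries form a transitive system. We identify the $\alpha_p$ along them, call the resulting object $B_e$, and put
\[ B=\bigoplus_{e\in E}B_e . \]

\begin{prop}\label{Prop:Algebra}
The equalities $\alpha_p\alpha_q=\alpha_{pq}$ and ${}^a\alpha_p=\alpha_{apa^{-1}}$ make $B$ a commutative algebra in $\cD^F$, and $\Hom_{\cD}(1,B)=\C$. If $F$ is finite, then $B$ is a Q-system of dimension $|Z||F|/|\Gamma|$.
\end{prop}
\begin{proof}
For $\nu,\nu'\in\Omega$, the tensor product of $\pi(\nu)\colon\alpha_p\to\alpha_{\nu p}$ and $\pi(\nu')\colon\alpha_q\to\alpha_{\nu'q}$ is
\[ \pi(\nu)\,\alpha_p(\pi(\nu'))=\pi(\nu p\nu'p^{-1}), \]
which is the map \eqref{Eq:Transition} from $\alpha_{pq}$ to $\alpha_{\nu p\nu'q}$. Likewise $\alpha_a(\pi(\nu))=\pi(a\nu a^{-1})$. So the multiplication and the equivariant structure are well defined. On representatives they are identity operators, so they are associative, unital, and compatible with each other.

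To test commutativity on $B_e\otimes B_{e'}$, choose representatives with $p$ to the left of $q$. By Theorem \ref{Thm:Mueger}, the braiding of $\cD^F$ is then the identity operator $\alpha_p\alpha_q\to\alpha_{bqb^{-1}}\alpha_p$. The two sides multiply to the representatives $pq$ and $(bqb^{-1})p$, which are equal by \eqref{Eq:Braid}.

The summands of degree $1$ are the $B_z$ with $z\in Z$. If $z\neq1$, its component in $S$ is a nontrivial central element. Conjugation by a path to that element changes the vacuum representation into one with nonzero highest weight \cite{TL}. Hence $B_z\not\cong1$.

Finally, the $B_e$ are invertible and each multiplication $B_e\otimes B_{e'}\to B_{ee'}$ is unitary. For finite $E$ this makes $B$ a Q-system of dimension $|E|$, which is computed from \eqref{Eq:Exact}.
\end{proof}

\begin{defn}
Let $\cC_F$ be the braided category of unitary local $B$-modules $X=\bigoplus_f\rho_f$ in $\cD^F$ for which each $\rho_f$ has finite dimension.
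\end{defn}

\subsection{Modules as representations of paths}
We take every nonzero $\rho_f$ to be localized in $I$. We write $H_f$ for its Hilbert space, which is $H_0$, and we put $H_f=0$ if $\rho_f=0$.

\begin{lemma}\label{Lem:Modules}
Making $X=\bigoplus\rho_f$ a unitary $B$-module in $\cD^F$ is the same as giving unitaries
\[ W_f(p)\colon H_f\to H_{afb^{-1}}\qquad(p\in P\text{ with labels }a,b) \]
that are multiplicative in $p$ and satisfy $W_f(\nu)=\rho_f(\pi(\nu))$ for $\nu\in\Omega$.
\end{lemma}
\begin{proof}
Let $W$ be given. Since $\Omega$ is normal in $P$ and sectors are locally normal,
\[ W_f(p)\,\rho_f(x)\,W_f(p)^*=\rho_{afb^{-1}}(\alpha_px)\qquad(x\in\cA_\infty). \]
So for $a\in F$ and $p\in P_0$ we have intertwiners
\begin{equation}\label{Eq:Module}
u_a=W_f(a)U(a)^*\colon{}^a\rho_f\to\rho_{afa^{-1}},\qquad \mu_p=W_f(p^{-1})\colon\rho_f\alpha_p\to\rho_{fb}.
\end{equation}
Under these formulas the axioms correspond one by one. The identity $u_{aa'}=u_a\alpha_a(u_{a'})$ is multiplicativity on $F$. Associativity $\mu_q\mu_p=\mu_{pq}$ is multiplicativity on $P_0$. Equivariance $u_a\alpha_a(\mu_p)=\mu_{apa^{-1}}u_a$ is the relation of the semidirect product. Compatibility with \eqref{Eq:Transition} reads $\mu_{\nu p}\,\rho_f(\pi(\nu))=\mu_p$, which is the condition on $\Omega$. Thus \eqref{Eq:Module} can be read in either direction.
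\end{proof}

The group $P$ only contains gauge transformations that are constant near the point where the circle was cut. The next lemma shows that locality of a module is exactly the condition needed to close the cut.

\begin{lemma}\label{Lem:Locality}
The module $X$ is local if and only if the following holds for all $f$ with $\rho_f\neq0$. Whenever $r\in P$ defines a morphism $f\to f$ equal to $i_J(n)$ with $n\in\tL_JK$, we have $W_f(r)=\pi(n)$.
\end{lemma}
\begin{proof}
We compute the double braiding on $\rho_f\otimes B_e$. Represent $e$ by $p$, with right label $b$, localized to the right of $I$. Represent $fef^{-1}$ by $q$, localized to the left of $I$. Put
\[ b'=fbf^{-1},\qquad p'=fpf^{-1},\qquad \nu=qp'^{-1}\in\Omega . \]
The braiding $c_{X,B}$ is the identity operator $\rho_f\alpha_p\to\alpha_{p'}\rho_f$. To apply $c_{B,X}$, first pass to the representative $q$ by means of $\pi(\nu)$. The crossed braiding $\alpha_q\rho_f\to{}^{b'}\!\rho_f\,\alpha_q$ is then the identity operator, and it is followed by $u_{b'}$. So locality says $\mu_q\,u_{b'}\,\pi(\nu)=\mu_p$. By \eqref{Eq:Module}, this is
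\begin{equation}\label{Eq:Monodromy}
W_f(r)=\pi(\nu)^*U(b'),\qquad\text{where } r=p\cdot q^{-1}b'.
\end{equation}

The path $r$ has labels $(b',b)$, so it is a morphism $f\to f$, and it is trivial near $\bar I$. Therefore $r=i_J(n)$, where $n$ is obtained by gluing $p'(\,\cdot+1)$ on $[-\frac13,0]$ to $q^{-1}b'$ on $[0,\frac13]$ along their identifications with $\hat b'$. The two pieces match in $K$ because $p'$ and $q$ have the same class $(k,b')\in E$. Making the same gluing for the trivial bundle shows that the image of $n$ in $\tL K$ is $\nu^{-1}k$, with $k$ a constant loop. Since $\pi(k)=U(b')$, the right side of \eqref{Eq:Monodromy} is $\pi(n)$.

Every pair $(r,n)$ in the statement arises in this way. Indeed, the labels of $r$ have the form $(b',b)$ with $b'=fbf^{-1}$. Cutting $r$ at $\frac12$, where it is trivial, writes it as $p\cdot q^{-1}b'$ with $p$ and $q$ localized as above. Both $fpf^{-1}$ and $q$ then have class $(n(0),b')$.
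\end{proof}

\subsection{Proof of equivalence}

\begin{thm}\label{Thm:Equivalence}
For every frame $F$, restriction along \eqref{Eq:PathMorphism} defines an equivalence $\Rep(G,\lambda)\to\cC_F$.
\end{thm}
\begin{proof}
Since $F\to\Gamma$ is onto, $\cL$ is equivalent to its pullback $\cL_F$ with object set $F$. Let $W\in\Rep(G,\lambda)$. By Proposition \ref{Prop:Energy}, Lemma \ref{Lem:Sectors} and Remark \ref{Rem:Sectors}, its value at $f$ is given by some $\rho_f\in\cD_f$ through \eqref{Eq:Dictionary}. Lemma \ref{Lem:Modules} makes $\bigoplus\rho_f$ a $B$-module, and Lemma \ref{Lem:Locality} shows that it is local. This defines the functor.

We claim that every morphism $\hat\gamma\colon f\to f'$ of $\cL_F$ factors as
\begin{equation}\label{Eq:Factor}
\hat\gamma=p\cdot i_J(n),\qquad p\in P,\quad n\in\tL_JK .
\end{equation}
Choose $a\in F$ in the component of $G$ that contains $\gamma$, and choose $n$ lifting $a^{-1}\gamma$ near $0$. Then $\hat\gamma\, i_J(n)^{-1}$ equals $a$ near $0$ and $b=f'^{-1}af$ near $1$, so it comes from $P$. Module maps intertwine $P$ by \eqref{Eq:Module}, and they intertwine $\tL_JK$ by Lemma \ref{Lem:Sectors}. So the functor is fully faithful.

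Now let $X\in\cC_F$, with operators $W_f(p)$ as in Lemma \ref{Lem:Modules}. Using \eqref{Eq:Factor}, define
\[ W(\hat\gamma)=W_f(p)\,\pi(n). \]
If $p\,i_J(n)=p'i_J(n')$, then $r=p'^{-1}p$ is a morphism $f\to f$ equal to $i_J(n'n^{-1})$. So $W$ is well defined by Lemma \ref{Lem:Locality}. It is multiplicative provided that
\[ W_f(p)\,\pi(n)\,W_f(p)^*=\pi(\gamma n\gamma^{-1}), \]
where $\gamma$ is the restriction to $J$ of the morphism \eqref{Eq:PathMorphism}. For $n$ supported away from $0$, this follows from multiplicativity on $P$. As in \eqref{Eq:Conjugation}, strong additivity extends it to all $n$.

At each $f$, the representation $W$ is given by \eqref{Eq:Dictionary}. It is therefore locally normal and of finite length. By Proposition \ref{Prop:Energy} it belongs to $\Rep(G,\lambda)$, and its image is $X$.
\end{proof}

\begin{thm}\label{Thm:Main}
Let $G$ be a compact Lie group, and let $\lambda\in H^4(BG;\Z)$ be positive. Then $\Rep(G,\lambda)$ is a unitary modular tensor category. Up to braided equivalence, this structure depends only on $(G,\lambda)$. Its global dimension is
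\begin{equation}\label{Eq:Dimension}
\dim\Rep(G,\lambda)=\frac{|\Gamma|^2}{|Z|^2}\,\dim\Rep\,\cA .
\end{equation}
\end{thm}
\begin{proof}
Choose a finite frame by Lemma \ref{Lem:Frame}. Theorems \ref{Thm:Mueger} and \ref{Thm:Standard} and Proposition \ref{Prop:Algebra} show that $\cC_F$ is unitary and modular, with dimension \eqref{Eq:Dimension}. We transport this structure by Theorem \ref{Thm:Equivalence}.

The gerbe is unique up to isomorphism, so it remains to compare frames. For any frame $F$, choose representatives $h_1,\dots,h_m\in F$ of $\Gamma$, and put $B_Z=\bigoplus_{z\in Z}B_z$. By \eqref{Eq:Exact}, the group $E/Z$ acts freely on the set of degrees $F$ with quotient $\Gamma$. Hence the relative tensor product is
\begin{equation}\label{Eq:Fusion}
(X\otimes_BY)_f\cong\bigoplus_{i=1}^m X_{h_i}\otimes_{B_Z}Y_{h_i^{-1}f}.
\end{equation}

Let $F'\subset F$ be a subgroup that is itself a frame. Restricting degrees and symmetries gives a functor $\cC_F\to\cC_{F'}$. It commutes with the functors of Theorem \ref{Thm:Equivalence}, so it is an equivalence. The maps $X_h\otimes Y_{h'}\to(X\otimes_BY)_{hh'}$, for $h,h'\in F'$, make it lax monoidal. They respect the braidings, which are given by the same operators for both frames. Choosing the $h_i$ in $F'$, we see from \eqref{Eq:Fusion} that the lax structure is invertible. So restriction is a braided equivalence.

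Finally, two frames $F_1$ and $F_2$ are both contained in the frame $F_1*F_2$. Indeed, a monoidal functor is a pointed map of classifying spaces, and $B(F_1*F_2)\simeq BF_1\vee BF_2$.
\end{proof}

Formula \eqref{Eq:Fusion} is the expected rule for a pair of pants. One fuses twisted representations and sums over the ways of factoring the holonomy in $\Gamma$.

\section{Applications}\label{Sec:Applications}

\subsection{Chern--Simons theory}
By \cite{RT,Tur}, Theorem \ref{Thm:Main} yields a unitary 3-dimensional topological field theory $Z_{G,\lambda}$, with the usual framing anomaly. It gives invariants of 3-manifolds and of links labelled by representations of twisted loop groups. The invariant of $S^3$ is the inverse square root of the global dimension, so \eqref{Eq:Dimension} becomes
\[ \vol(G)\,Z_{G,\lambda}(S^3)=\vol(K)\,Z_{K,\lambda}(S^3). \]
This is the dependence on the gauge group that the functional integral predicts. The next result compares the theory with the known ones.

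\begin{prop}\label{Prop:Cases}\
\begin{enumerate}
\item If $G$ is connected, $\Rep(G,\lambda)$ is the category of the chiral Wess--Zumino--Witten model, which is the simple current extension of $\cA$ along $Z$.
\item If $G$ is finite, $\Rep(G,\lambda)$ is the Drinfeld center of $\Hilb_G^{\omega}$, where $\omega\in H^3(G;S^1)$ corresponds to $\lambda$ up to the sign fixed by orientations.
\item In general $\Rep(\Gamma)$ is a braided subcategory of $\Rep(G,\lambda)$. If $H\subset G$ is an open subgroup, the local modules over $\Fun(G/H)\in\Rep(\Gamma)$ form $\Rep(H,\lambda|_H)$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), take $F=1$, so that $B=B_Z$.

For (2), $\cD=\Hilb_F$ and $\cD^F$ is its center. The group $P_0$ consists of the pairs $(b,\,1\cong\hat b)$, so the crossed module $P_0\to F$ presents the 2-group $\cG(\pt)$. The $B$-modules in $\Hilb_F$ therefore form its linearization $\Hilb_G^\omega$. By \cite{Sch}, the center of this category of modules is the category of local modules in the center.

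For (3), the double braiding of $V\in\Rep(F)\subset\cD^F$ with an object of degree $f$ is the action of $f$ on $V$. By \eqref{Eq:Exact}, $B$ centralizes $\Rep(\Gamma)$. So $V\mapsto V\otimes B$ is a braided functor $\Rep(\Gamma)\to\cC_F$, and it is fully faithful because $\Hom_\cD(1,B)=\C$. The preimage $F'\subset F$ of $H$ is a frame for $H$, with the same algebra $B$. Modules over $\Fun(F/F')$ in $\cD^F$ are the $F'$-equivariant objects of $\cD$, and they are local exactly when their degrees lie in $F'$. Thus the local modules over $\Fun(F/F')\otimes B$ form $\cC_{F'}$.
\end{proof}

Taking $H=G_0$ shows that $\Rep(G,\lambda)$ is a gauging of $\Rep(G_0,\lambda)$ by $\Gamma$. In particular, an extension of the level from $G_0$ to $G$ produces a symmetry for which both obstructions of \cite{ENO} vanish.

\begin{example}
Let $G$ be the normalizer of the maximal torus of $SU(2)$, which is not a semidirect product. Let $\lambda$ be the restriction of level $k\geq1$. The group $\tL T$ has $2k$ irreducible positive energy representations, and $\Gamma=\Z/2$ fixes two of them. So the trivial bundle contributes $(k-1)+4$ simple objects. The gauge group of the other bundle is $V\rtimes\Z/4$, and it contributes four. Hence $\Rep(G,\lambda)$ has rank $k+7$ and global dimension $8k$.
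\end{example}

\subsection{Twisted $K$-theory}
Let $\sigma$ be the graded twisting of the conjugation action defined by the spinors of the twisted loop algebras. For any compact $G$, Freed--Hopkins--Teleman \cite{FHT1} identify the equivariant $K$-theory of $G$, twisted by $\tau_\lambda+\sigma$, with the free abelian group on the irreducible positive energy representations of all twisted loop groups at level $\lambda$. Theorem \ref{Thm:Main} supplies a modular category behind this group.

\begin{cor}
The Grothendieck group of the modular tensor category $\Rep(G,\lambda)$ is $K_G^{\tau_\lambda+\sigma}(G)\oplus K_G^{\tau_\lambda+\sigma+1}(G)$. Its complexification is the state space $Z_{G,\lambda}(S^1\times S^1)$.
\end{cor}

This is a statement about groups. We do not compare \eqref{Eq:Fusion} with the topological product of \cite{FHT2}.

\subsection{Chiral conformal field theories}
Moore and Seiberg proposed that Chern--Simons theories with compact gauge group correspond to rational chiral theories. The direction from gauge groups to chiral theories holds in the following form.

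\begin{thm}\label{Thm:Net}
For every compact Lie group $G$ and every positive level $\lambda$, there is a completely rational conformal net whose representation category is braided equivalent to $\Rep(G,\lambda)$.
\end{thm}
\begin{proof}
Choose a finite frame $F$. It acts faithfully, by permutations, on a tensor power of the $E_8$ lattice net. This net has no nontrivial untwisted sectors, so by Theorem \ref{Thm:Mueger} its twisted sectors form a pointed category, with a class in $H^3(F;S^1)$.

For a diagonal action on a tensor product of nets, external products embed the degreewise product of the two crossed categories into the crossed category of the product. A count of global dimensions shows that this is an equivalence. In particular the classes in $H^3(F;S^1)$ add. Taking a further $|F|$-fold tensor power, we obtain a net $\cH$ with a faithful action of $F$ and crossed category $\Hilb_F$ (c.f. \cite{EG}).

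The action of $F$ on $\cA\otimes\cH$ is faithful, and its crossed category is $\cD$. So $(\cA\otimes\cH)^F$ is completely rational \cite{Xu}, with representation category $\cD^F$. The Q-system $B$ defines a local extension of this net of finite index \cite{LR}. The extension is completely rational, and its representations are the local $B$-modules \cite{BKL}. Now apply Theorem \ref{Thm:Equivalence}.
\end{proof}

\end{document}
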